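# Rational curves as Bethe vectors: a quantum Shapiro–Shapiro theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify rational curves in the Grassmannian with the eigenstates of an integrable model whose states are non-intersecting walks on the cylinder. The Plücker coefficients of the curves are the joint eigenvalues of explicit commuting operators in a unitary representation of the affine Hecke algebra at a root of unity. These operators generate the coordinate ring of a fibre of a discrete Wronski map. It follows that a rational curve of any degree is real if its discrete Wronskian has only real zeros. We give explicit real Schubert conditions for which all curves counted by a quantum Kostka number are real and distinct, together with a bijection between these curves and vicious or osculating walks. The reality theorem of Mukhin, Tarasov and Varchenko is a limit of the case of degree zero.

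**2020 Mathematics Subject Classification.** 14N35, 14P05, 05E10, 20C08, 82B23.

**Keywords.** Quantum cohomology, Wronski map, real Schubert calculus, Bethe ansatz, roots of unity.

## 1. Introduction

Fix $n,k\ge1$ with $N=n+k\ge3$. Write $\mathrm{Gr}$ for the Grassmannian of $n$-planes in $\mathbb C^N$ and $s_\lambda$ for its Schubert classes, where $\lambda$ runs over the set $(n,k)$ of partitions inside the $n\times k$ box. The structure constants of $qH^*(\mathrm{Gr})$ count rational curves. Korff [Ko] constructed this ring from commuting transfer matrices. In his models, multiplication by $h_r=s_{(r)}$ and $e_r=s_{(1^r)}$ is described by vicious and osculating walks on a cylinder. The approach now extends to quantum K-theory [GKM], and a positive rule for the three-point invariants is known [BKPT].

These results concern the *number* of curves. Here we show that an integrable model built on the walks computes the curves themselves. In degree zero, the identification of solutions of Schubert problems with Bethe vectors is due to Mukhin, Tarasov and Varchenko, and it proved the conjecture of B. and M. Shapiro [MTV1, MTV2]. We obtain a counterpart in every degree.

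### 1.1. The discrete Wronskian and real curves

Put $\zeta=e^{\pi i/N}$, $\omega=\zeta^2$ and $[a]=(\zeta^a-\zeta^{-a})/(\zeta-\zeta^{-1})$. Identify $\mathbb C^N$ with the polynomials in $x$ of degree less than $N$.

A *curve* is a morphism $\gamma:\mathbb P^1\to\mathrm{Gr}$. Choose polynomials $F_1(t,x),\dots,F_n(t,x)$ which form a basis of $\gamma(t)$ for every $t\in\mathbb C$, and set $f_b(x)=F_b(x^N,x)$. The *discrete Wronskian*
$$\mathrm{Wr}_\gamma(x)=\det\big(f_b(\zeta^{2j-n-1}x)\big)_{1\le b,j\le n}$$
is determined by $\gamma$ up to a nonzero constant. Let
$$\Sigma=\{ae^{i\theta}: a\in\mathbb R\setminus\{0\},\ |\theta|<\pi/N\}.$$

**Theorem 1.1 (reality).** *If all zeros of $\mathrm{Wr}_\gamma$ are real, then $\gamma$ is defined over $\mathbb R$. The same holds if $\mathrm{Wr}_\gamma$ is proportional to a real polynomial with all zeros in $\Sigma\cup\{0\}$.*

### 1.2. Quantum Kostka numbers count real curves

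Let $X^\mu$ and $X_\nu$ be the opposite Schubert varieties, for the monomial basis, of codimension $|\mu|$ and dimension $|\nu|$. The *$s$-string centred at $a\in\mathbb C^*$* is the set $\{a\zeta^{s-1},a\zeta^{s-3},\dots,a\zeta^{1-s}\}$. For $1\le s\le N-1$ consider the condition

> $\Omega_s(a)$: evaluation on this string, as a map $\gamma\big((-1)^{s-1}a^N\big)\to\mathbb C^s$, does not have maximal rank.

This is a special Schubert condition of codimension $r=|s-n|+1$. Its class is $h_r$ if $s\ge n$ and $e_r$ if $s\le n$. It is real when $a$ is real.

Fix $\mu,\nu\in(n,k)$ and $d\ge0$, and put $m=|\nu|+dN-|\mu|$. Choose $s_1,\dots,s_l$ whose codimensions $r_1,\dots,r_l$ add up to $m$. We study the curves of degree $d$ satisfying
$$\gamma(0)\in X^\mu,\qquad \gamma(\infty)\in X_\nu,\qquad \Omega_{s_1}(a_1),\ \dots,\ \Omega_{s_l}(a_l).\tag{1.1}$$
Let $K$ be the coefficient of $q^ds_\nu$ in the product of $s_\mu$ with the $l$ special classes. If all $s_i\ge n$, it is a quantum Kostka number and counts vicious walks. If all $s_i\le n$, it counts osculating walks. In general it counts walks with rows of both kinds.

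**Theorem 1.2 (transversality and bijection).** *Let $a_1,\dots,a_l$ be any real numbers with $0<|a_1|<\dots<|a_l|$. Then the scheme of solutions of (1.1) consists of $K$ reduced points, all of them real. Continuation to the regime $|a_1|\ll\dots\ll|a_l|$ gives a bijection between these curves and the walker configurations counted by $K$.*

### 1.3. Commuting operators on the space of walks

A position of $n$ walkers on the cylinder, or *cylindric loop*, is an element of
$$\mathcal A=\{\kappa\in\mathbb Z^n:\kappa_1<\dots<\kappa_n<\kappa_1+N\}.$$
We order $\mathcal A$ componentwise, put $|\kappa|=\kappa_1+\dots+\kappa_n$, and extend $\kappa$ by $\kappa_{a+n}=\kappa_a+N$. For $\lambda\in(n,k)$ set $\lambda[0]_a=\lambda_{n+1-a}+a-1$ for $1\le a\le n$, and $\lambda[d]_a=\lambda[0]_{a+d}$.

Assume $\mu[0]\le\nu[d]$. Let $\mathcal I$ be the interval between them, with rank function $\operatorname{rk}\kappa=|\kappa|-|\mu[0]|$. A *walk* is a maximal chain in $\mathcal I$. It has $m$ steps, each moving one walker by one site.

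Let $\mathcal H$ be the Hilbert space with the walks as an orthonormal basis, and let $P_\kappa$ project onto the walks through $\kappa$. The Hecke algebra of $\mathfrak S_m$ acts on $\mathcal H$ by unitary operators $T_w$, recalled in Section 3.1. For $S\subset\{1,\dots,m\}$, let $w_S$ be the shortest permutation taking $S$ to $\{1,\dots,|S|\}$. For $\xi\in\mathbb C^m$ define
$$\beta^\kappa(\xi)=\sum_{|S|=\operatorname{rk}\kappa}\xi_S\;T_{w_S}^{-1}P_\kappa T_{w_S},\qquad \xi_S=\prod_{i\in S}\xi_i .\tag{1.2}$$

On the geometric side, regard $\mathbb C[x]$ as a free module over $\mathbb C[t]$, with $t=x^N$. In its $n$-th exterior power, a curve has *Plücker coefficients* $p_\kappa$ defined by
$$p=f_1\wedge\dots\wedge f_n=\sum_{\kappa\in\mathcal A,\ \kappa_1\ge0}p_\kappa\;x^{\kappa_1}\wedge\dots\wedge x^{\kappa_n}.\tag{1.3}$$
Put $D_\kappa=\prod_{1\le a<b\le n}[\kappa_b-\kappa_a]>0$.

Call $W(x)=\prod_{i=1}^m(1+\xi_ix)$ *admissible* if it has degree $m$ and no factor of the form $x^N-c$. For such $W$, let $Z_W$ be the scheme of curves of degree $d$ with $\gamma(0)\in X^\mu$, $\gamma(\infty)\in X_\nu$ and $\mathrm{Wr}_\gamma$ proportional to $x^{|\mu[0]|}W$. On it we normalise $p$ by $D_{\mu[0]}p_{\mu[0]}=1$.

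**Theorem 1.3 (completeness of the Bethe ansatz).**

1. *For every $\xi$ the operators $\beta^\kappa(\xi)$, $\kappa\in\mathcal I$, commute.*
2. *Let $W$ be admissible, and order the $\xi_i$ so that equal ones are adjacent. Then $D_\kappa p_\kappa\mapsto\beta^\kappa(\xi)$ is an isomorphism from $\mathbb C[Z_W]$ onto the algebra generated by these operators. The space $\mathcal H$ is free of rank one over this algebra.*
3. *If $W$ is real of degree $m$ with all zeros in $\Sigma$, then $Z_W$ consists of $\dim\mathcal H$ reduced real points. If all zeros are negative, then $p_\kappa>0$ at each of these points for every $\kappa\in\mathcal I$.*

### 1.4. Relation to earlier work

The Shapiro conjecture was proved for $n=2$ in [EG] and in general in [MTV1]. Theorem 1.3(2) is modelled on [MTV2]. Versions for additive difference Wronskians, including reality for zeros in a strip, are in [MTV3, MTV4]. Karp and Purbhoo [KP] expressed the Plücker coordinates of solutions as sums over subsets in $\mathbb C[\mathfrak S_m]$ and deduced total nonnegativity. Formula (1.2) is a braided version of theirs. The view of transfer matrices as Plücker coordinates, or as a tau function, goes back to [KLWZ, AKLTZ].

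The reality theorems just cited concern points of Grassmannians. For positive degree, Sottile [So] proved reality for certain divisor conditions whose parameters are sufficiently far apart. We know of no earlier theorem in positive degree which holds for all real zeros. The poset $\mathcal A$ and the coordinates (1.3) are those of [RRW, SS].

The space $\mathcal H$ is a state space of the critical restricted solid-on-solid (RSOS) model [JMO, We], whose Bethe ansatz was studied in [BR]. The factors $x^N-c$ that we exclude are the complete strings familiar from the Bethe ansatz at roots of unity [FM].

The new ingredients are the interpretation of this model in terms of rational curves and the factorisation in Lemma 3.2. None of the theorems above on Wronski maps is used in the proofs. We allow arbitrary Schubert conditions at $0$ and $\infty$ and special ones elsewhere. Reality for three or more arbitrary conditions is not claimed.

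### 1.5. Outline of the article

Section 2 treats the geometry of the Wronski map. Section 3 proves that the operators (1.2) commute and satisfy the Plücker relations. Section 4 proves Theorems 1.3 and 1.1. Section 5 passes to vicious and osculating walks and proves Theorem 1.2.

## 2. Preliminaries

A pair $\kappa\le\kappa'$ in $\mathcal A$ is a *horizontal strip* if $\kappa'_a<\kappa_{a+1}$ for all $a$. It is a *vertical strip* if $\kappa'_a\le\kappa_a+1$ for all $a$. These are the single rows of the vicious and osculating walker models [Ko].

We use two standard facts.

- The number $K$ counts the degree $d$ curves which send fixed distinct points to general translates of the Schubert varieties in (1.1); see [Be] and [FP, §10].
- By the quantum Pieri rule [Be, Po], $K$ is the number of chains
$$\mu[0]=\kappa^0\le\kappa^1\le\dots\le\kappa^l=\nu[d]\tag{2.1}$$
whose $i$-th step is a strip of size $r_i$, horizontal if $s_i\ge n$ and vertical otherwise. In particular $K=\dim\mathcal H$ when all $s_i=n$.

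The wedges in (1.3) form a basis over $\mathbb C$, since the wedge indexed by $\lambda[e]$ is $\pm t^e$ times the one indexed by $\lambda[0]$. Call $p$ *decomposable* if $p(t)\in\bigwedge^n\mathbb C^N$ is decomposable for all $t$. Since $\mathbb C[t]$ is a principal ideal domain, such a $p$ has the form $f_1\wedge\dots\wedge f_n$. Curves correspond to decomposable $p$ with $p(t)\ne0$ for all $t\in\mathbb C$, up to scalars.

The points $\zeta^{2j-n-1}x$ all have the same $N$-th power, so the Wronskian depends only on $p$, and it does so linearly. Vandermonde's formula gives, up to a fixed nonzero constant,
$$\mathrm{Wr}_p(x)=\sum_\kappa D_\kappa p_\kappa x^{|\kappa|}.\tag{2.2}$$

**Lemma 2.1.** *The support of a nonzero decomposable $p$ has a least and a greatest element.*

*Proof.* Suppose the lowest exponents of two of the $f_b$ are congruent modulo $N$. Subtracting a $\mathbb C[t]$-multiple of one from the other raises one of these exponents. Their sum is bounded by $|\kappa|$ for any $\kappa$ in the support. So we may assume that the lowest exponents $j_1,\dots,j_n$ are distinct modulo $N$.

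Then $x^{j_1}\wedge\dots\wedge x^{j_n}$ is the unique term of lowest degree in $p$. Every other term comes from a tuple $j'\ge j$. The function
$$H_j(c)=\sum_{a=1}^n\lfloor (j_a-c)/N\rfloor,\qquad c\in\mathbb Z,$$
is increasing in $j$. It is unchanged when entries are permuted or $N$ is moved from one entry to another, and these are the operations which bring a wedge to the form (1.3). For $\kappa\in\mathcal A$ we have $H_\kappa(c)=1-\min\{a\in\mathbb Z:\kappa_a\ge c\}$, so $H_{\kappa'}\ge H_\kappa$ implies $\kappa'\ge\kappa$. This gives a least element. The same argument with highest exponents gives a greatest one. ∎

For a curve of degree $d$, the extreme elements are $\mu[0]$ and $\nu[d]$ exactly when $\gamma(0)$ and $\gamma(\infty)$ lie in the open cells of $X^\mu$ and $X_\nu$. Hence the closed conditions $\gamma(0)\in X^\mu$ and $\gamma(\infty)\in X_\nu$ force the support to lie in $\mathcal I$.

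Let $Z$ be the reduced affine variety of decomposable $p$ supported on $\mathcal I$ with $D_{\mu[0]}p_{\mu[0]}=1$. Let $\mathcal W$ be the affine space of polynomials of degree at most $m$ with constant term $1$. The *Wronski map* is
$$\mathrm w:Z\to\mathcal W,\qquad \mathrm w(p)=\sum_{\kappa\in\mathcal I}D_\kappa p_\kappa x^{\operatorname{rk}\kappa}.$$

**Lemma 2.2.** *The map $\mathrm w$ is finite. If $W$ is admissible, then $\mathrm w^{-1}(W)=Z_W$, and $Z$ is smooth of dimension $m$ along this fibre.*

*Proof.* By Lemma 2.1, the linear map (2.2) does not vanish on any nonzero decomposable $p$. It is therefore finite on the cone of decomposable elements supported on $\mathcal I$, and so $\mathrm w$ is finite.

If $p\in Z$ and $p(c)=0$, then $c\ne0$ and $(-1)^{n-1}x^N-c$ divides $\mathrm w(p)$. So an admissible fibre lies in the open subset $U\subset Z$ where $p$ has no zeros and $p_{\nu[d]}\ne0$.

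The space $\mathrm{Mor}_d$ of curves of degree $d$ is smooth of dimension $nk+dN$, and $\gamma\mapsto[p]$ is a locally closed embedding. It identifies $U$ with the locus where $\gamma(0)$ and $\gamma(\infty)$ lie in the two open cells. Two opposite flags are in general position, so this locus is smooth of dimension $m$ by Kleiman's theorem. ∎

**Lemma 2.3.** *Let $a_1,\dots,a_l\in\mathbb C^*$ have distinct absolute values. Let $W\in\mathcal W$ vanish on the $r_i$-strings centred at the $a_i$. Then $W$ is admissible, every solution of (1.1) lies in $Z_W$, and the scheme of solutions has length at most $K$.*

*Proof.* The $m$ zeros of $W$ are distinct, and fewer than $N$ lie on any circle about $0$. So $W$ is admissible. The condition $\Omega_s(a)$ makes evaluation singular on every $n$-string which contains, or is contained in, the given $s$-string. The centres of these $n$-strings form the $r$-string centred at $a$. By (2.2) and Lemma 2.1, every solution therefore lies in the finite set $Z_W$.

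Now move the $l+2$ Schubert varieties by elements of $GL_N$. The incidence scheme in $\mathrm{Mor}_d\times GL_N^{l+2}$ is a locally trivial fibration over $\mathrm{Mor}_d$. It is Cohen–Macaulay, because Schubert varieties are, and it has pure dimension $\dim GL_N^{l+2}$. Its projection to $GL_N^{l+2}$ is thus flat at isolated points of fibres. Hence a finite fibre has length at most that of the general fibre, which consists of $K$ reduced points. ∎

## 3. The affine Hecke algebra and Plücker relations

### 3.1. Two representations

We now also allow $\zeta$ to be an indeterminate or a real number, keeping $\omega=\zeta^2$. The affine Hecke algebra $\widehat H_m$ has generators $T_1,\dots,T_{m-1}$ and commuting generators $Y_1^{\pm1},\dots,Y_m^{\pm1}$. They satisfy the braid relations and
$$(T_i-\zeta)(T_i+\zeta^{-1})=0,\qquad T_iY_iT_i=Y_{i+1},\qquad T_iY_j=Y_jT_i\quad(j\ne i,i+1).$$
Set
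$$\sigma(y,y')=\frac{\zeta y'-\zeta^{-1}y}{y'-y},\qquad g(y,y')=\sigma(y,y')\sigma(y',y).$$
For a sequence $\mathbf y=(y_1,\dots,y_m)$, let $\mathbf y^{(i)}$ be obtained by exchanging $y_i$ and $y_{i+1}$. We use the same notation for $\xi$. Young's orthogonal form is
$$Y_i|\mathbf y\rangle=y_i|\mathbf y\rangle,\qquad (T_i+\zeta^{-1})|\mathbf y\rangle=\sigma(y_i,y_{i+1})|\mathbf y\rangle+\sqrt{g(y_i,y_{i+1})}\,|\mathbf y^{(i)}\rangle.\tag{3.1}$$
It defines a representation in each of the following two settings; see [We, §2] and [Ra].

**The space of walks.** Let $\zeta=e^{\pi i/N}$. Encode a walk by $y_i=\omega^{c_i}$, where its $i$-th step moves a walker from $c_i$ to $c_i+1$. If $y'=\omega^\delta y$ with $0<\delta<N$, then
$$\sigma(y,y')=[\delta+1]/[\delta]\ge0,\qquad \sigma(y',y)=[\delta-1]/[\delta]\ge0 .$$
Consecutive entries of a walk are distinct. Two consecutive steps can be exchanged unless $\delta\in\{1,N-1\}$, which is exactly when $g=0$. The operator $T_i+\zeta^{-1}$ is real symmetric, and the eigenvalues of $T_i$ have modulus one. So $T_i$ is unitary on $\mathcal H$.

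**Generic modules.** Let $\zeta>1$, and let $\eta_1,\dots,\eta_m>0$ have all their mutual ratios outside $[\omega^{-1},\omega]$. Let $M(\eta)$ have the $m!$ orderings of $\eta$ as its basis. It is irreducible, because the $Y_i$ separate the basis vectors and the $T_i$ connect them.

By triangularity, the vectors $T_w|\eta\rangle$ are linearly independent. Every element of $\widehat H_m$ has the form $\sum_wT_wf_w(Y)$, and the allowed parameters are Zariski dense. Hence *an identity which holds in all generic modules holds in $\widehat H_m$ over $\mathbb C[\zeta^{\pm1}]$, and therefore on $\mathcal H$.*

### 3.2. Exchange relation and cyclic symmetry

Let $\varphi$ be a symmetric polynomial in $Y_1,\dots,Y_r$. It commutes with $T_i$ for $i\ne r$. For $|S|=r$, the element
$$\varphi_S=T_w^{-1}\varphi\,T_w$$
is therefore the same for all $w$ with $w(S)=\{1,\dots,r\}$. Moreover $T_uT_{w_S}=T_{uw_S}$ for $u\in\mathfrak S_{|S|}$. So for a set $S$ of any size and an $r$-element subset $J\subset\{1,\dots,|S|\}$,
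$$T_{w_S}^{-1}\varphi_JT_{w_S}=\varphi_{w_S^{-1}(J)}.\tag{3.2}$$
Similarly, $T_i$ commutes with $\varphi_S$ if $S$ contains both or neither of $i,i+1$. If $i\in S$ and $i+1\notin S$, then
$$T_i^{-1}\varphi_ST_i=\varphi_{(S\setminus\{i\})\cup\{i+1\}}.\tag{3.3}$$
Define
$$B(\varphi;\xi)=\sum_{|S|=r}\xi_S\varphi_S,\qquad R_i(\xi)=\xi_{i+1}T_i-\xi_iT_i^{-1},\qquad \Pi=Y_1T_1\cdots T_{m-1}.$$
Note that $\Pi T_i=T_{i+1}\Pi$ for $i\le m-2$.

**Lemma 3.1.** *We have*
$$R_i(\xi)B(\varphi;\xi)=B(\varphi;\xi^{(i)})R_i(\xi),\tag{3.4}$$
$$\Pi\,B(\varphi;\xi_1,\dots,\xi_m)=B(\varphi;\xi_m,\xi_1,\dots,\xi_{m-1})\,\Pi.\tag{3.5}$$

*Proof.* By (3.3), the first identity reduces to
$$(bT-aT^{-1})(aA+bT^{-1}AT)=(bA+aT^{-1}AT)(bT-aT^{-1}).$$
This holds for any $A$ and any scalars $a,b$, because $T-T^{-1}$ is a scalar.

For the second, let $S^+=S+1$ modulo $m$. Using $\Pi T_i=T_{i+1}\Pi$ we find
$$T_{w_{S^+}}\Pi\,T_{w_S}^{-1}=\begin{cases}T_r\cdots T_1\Pi=Y_{r+1}T_{r+1}\cdots T_{m-1},& m\notin S,\\ \Pi\,(T_r\cdots T_{m-1})^{-1}=Y_1T_1\cdots T_{r-1},& m\in S.\end{cases}$$
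Both elements commute with $\varphi$. Hence $\Pi\varphi_S=\varphi_{S^+}\Pi$. ∎

### 3.3. Factorisation

In $M(\eta)$, let $P_J$ project onto the orderings whose first $|J|$ entries are the $\eta_j$ with $j\in J$. This operator is a symmetric polynomial in $Y_1,\dots,Y_{|J|}$. Put $B^J=B(P_J;\xi)$ and $B^j=B^{\{j\}}$. Then
$$B(\varphi;\xi)=\sum_{|J|=r}\varphi(\eta_j:j\in J)\,B^J .$$

**Lemma 3.2.** *The operators $B^j$ commute, and for every $J$*
$$\prod_{j\in J}B^j=\Big(\prod_{i<j\text{ in }J}g(\eta_i,\eta_j)\Big)B^J.\tag{3.6}$$

*Proof.* Write $B^j=\sum_s\xi_sA^j_s$, where $A_s^j=(P_{\{j\}})_{\{s\}}$.

*Reduction to $|J|=m$.* As a module over $\widehat H_r$, the space $M(\eta)$ is the sum of the images of the $P_I$ with $|I|=r$. The image of $P_I$ is a sum of copies of $M(\eta_i:i\in I)$. For $s\le r$, the operator $A_s^j$ preserves these copies and vanishes on them unless $j\in I$.

Let $J=\{j_1,\dots,j_r\}$, listed in any order. Consider a product $A^{j_1}_{s_1}\cdots A^{j_r}_{s_r}$ whose lower indices form the set $S$. By (3.2) it is conjugate, under $T_{w_S}$, to such a product with lower indices in $\{1,\dots,|S|\}$. It vanishes if $|S|<r$, since no set of that size contains $J$. Therefore
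$$B^{j_1}\cdots B^{j_r}=\sum_{|S|=r}\xi_S\,T_{w_S}^{-1}\Psi\,T_{w_S},\qquad \Psi=\sum_{u\in\mathfrak S_r}A^{j_1}_{u(1)}\cdots A^{j_r}_{u(r)}.$$
The operator $\Psi$ is supported on the image of $P_J$, and it acts there as it does when $m=r$. It suffices to treat that case.

*Commutativity.* For $m=2$ we have $B^1+B^2=\xi_1+\xi_2$, so the two operators commute. By the reduction, the $B^j$ commute for every $m$.

*The product is a scalar.* For $r=m$ we have $B^1\cdots B^m=\xi_1\cdots\xi_m\Psi$, with $\Psi$ independent of $\xi$. By (3.4), $\Psi$ commutes with all $T_i$. It commutes with $B^j$ for every $\xi$, hence with $A_1^j$, hence with $Y_1=\sum_j\eta_jA_1^j$. By Schur's lemma $\Psi$ is a scalar.

*Its value.* Let $J=\{2,\dots,m\}$. By induction on $|J|$ and the previous step,
$$B^1B^J=B^JB^1=c\,\xi_1\cdots\xi_m$$
for a scalar $c$. We must show that $c=\prod_{j>1}g(\eta_1,\eta_j)$. Write $B^J=\xi_1\cdots\xi_m\sum_s\xi_s^{-1}A'_s$. Comparing coefficients gives $A'_sA^1_1=0$ for $s\ne1$ and $\sum_sA^1_sA'_s=c$. Multiplying the second identity on the right by $A^1_1=P_{\{1\}}$ gives
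$$c\,P_{\{1\}}=P_{\{1\}}\,T_1^{-1}\cdots T_{m-1}^{-1}\,P_J\,T_{m-1}\cdots T_1\,P_{\{1\}}.$$
On the right, $\eta_1$ must travel from the first place to the last and back. So every factor $T_i^{\pm1}$ contributes its off-diagonal entry in (3.1). The product of these entries is $\prod_{j>1}g(\eta_1,\eta_j)$. ∎

### 3.4. The Plücker relations

Write $\Delta(z)=\prod_{a<b}(z_b-z_a)$, and set
$$\tau(f)=\sum_{r=0}^mB\big(f(Y_1)\cdots f(Y_r);\xi\big).$$
Below, $f$ depends rationally on variables $v_i$. In $\widehat H_m$ we expand it as a power series in the $v_i^{-1}$.

Let $\eta^J$ be the sequence with $j$-th entry $\eta_j$ for $j\in J$ and $\omega\eta_j$ otherwise. Put $\rho_j=\Delta(\eta^{\{j\}})/\Delta(\eta^\varnothing)$, which is nonzero. Comparing the factors for each pair of indices gives
$$\frac{\Delta(\eta^J)}{\Delta(\eta^\varnothing)}=\prod_{j\in J}\rho_j\prod_{i<j\text{ in }J}g(\eta_i,\eta_j)^{-1}.\tag{3.7}$$

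**Proposition 3.3.** *For fixed $\xi$, all elements $B(\varphi;\xi)$ commute. For any scalar $u$, the function*
$$\Phi(v_1,\dots,v_n)=\Delta(v)\,\tau(f),\qquad f(y)=u\prod_{a=1}^n\frac{v_a-y}{v_a-\omega y},$$
*satisfies*
$$\sum_{i=0}^n(-1)^i\,\Phi(v_1,\dots,v_{n-1},v'_i)\,\Phi(v'_0,\dots,\widehat{v'_i},\dots,v'_n)=0.\tag{3.8}$$

*Proof.* We may work in $M(\eta)$, where commutativity follows from Lemma 3.2. Let $\mathbf v(z)=(1,z,\dots,z^{m+n-1})$. Consider the determinant with rows
$$\mathbf v(\omega\eta_j)+u\rho_j^{-1}B^j\,\mathbf v(\eta_j)\quad(1\le j\le m),\qquad \frac{\mathbf v(v_a)}{\prod_j(v_a-\omega\eta_j)}\quad(1\le a\le n).$$
Its entries commute. Expand it linearly in the first $m$ rows and apply Vandermonde's formula. By (3.6) and (3.7) the result is $\Delta(\eta^\varnothing)\Phi(v)$. Now (3.8) is the Plücker identity for determinants with $m$ rows in common. ∎

We return to $\mathcal H$ and put $Q_\kappa(v)=\prod_{a=1}^n(v-\omega^{\kappa_a})$. On the image of $P_\kappa$, with $r=\operatorname{rk}\kappa$, a telescoping product gives
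$$\prod_{i=1}^r\frac{v-\omega Y_i}{v-Y_i}=\frac{Q_\kappa(v)}{Q_{\mu[0]}(v)}.\tag{3.9}$$
A loop is determined by $Q_\kappa$ and $|\kappa|$. Hence $P_\kappa$ is a symmetric polynomial in $Y_1,\dots,Y_r$, and $\beta^\kappa(\xi)=B(P_\kappa;\xi)$. This proves Theorem 1.3(1).

Write a joint eigenvalue of the $\beta^\kappa$ as $(D_\kappa p_\kappa)_{\kappa\in\mathcal I}$, and let $\varepsilon=\pm1$. The number $\Delta(\omega^{\kappa_1},\dots,\omega^{\kappa_n})$ is a fixed multiple of $\zeta^{(n-1)|\kappa|}D_\kappa$. So by (3.9), for $u\neq 0$ and
$$f(y)=\zeta^{n-1}u\prod_i\Big(\frac{v_i-\omega y}{v_i-y}\Big)^{\varepsilon},$$
the eigenvalue of $\tau(f)$ is a nonzero constant times $\prod_iQ_{\mu[0]}(v_i)^{-\varepsilon}$ times
$$\sum_\kappa p_\kappa u^{|\kappa|}\,\Delta(\omega^{\kappa_1},\dots,\omega^{\kappa_n})\prod_iQ_\kappa(v_i)^\varepsilon.\tag{3.10}$$

**Corollary 3.4.** *Every joint eigenvalue defines a point $p\in Z$ with $\mathrm w(p)=\prod_i(1+\xi_ix)$.*

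*Proof.* Take $\varepsilon=-1$ and $n$ variables $v_i$. By Cauchy's determinant formula, $\Delta(v)$ times (3.10) equals
$$\pm\sum_\kappa p_\kappa\det\Big(\frac{u^{\kappa_b}}{v_a-\omega^{\kappa_b}}\Big)_{1\le a,b\le n}.$$
This is the image of $p(u^N)$ under the $n$-th exterior power of the injective map
$$\mathbb C[x]/(x^N-u^N)\to\mathbb C(v),\qquad x^c\mapsto \frac{u^c}{v-\omega^c}.$$
Evaluations at points $v$ span the dual of the image of this map. So (3.8) says that $p(u^N)$ satisfies the Plücker relations for all $u\ne0$, and $p$ is decomposable.

Finally, the $P_\kappa$ of rank $r$ add up to the identity. So the $\beta^\kappa$ of rank $r$ add up to $\sum_{|S|=r}\xi_S$. ∎

## 4. Completeness of the Bethe ansatz and reality

### 4.1. The Bethe algebra

*Proof of Theorem 1.3(2).* **Step 1: general parameters.** Put $\xi_i=\epsilon^i$ and let $\epsilon\to0$. Then $\beta^\kappa/(\xi_1\cdots\xi_{\operatorname{rk}\kappa})\to P_\kappa$. The $P_\kappa$ separate the walks, so the joint spectrum is simple for general $\xi$.

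Corollary 3.4 then gives $\dim\mathcal H$ distinct points of $Z_W$. Every point of $Z_W$ satisfies the $m$ conditions $\Omega_n(-1/\xi_i)$. So by Lemma 2.3 there are no further points. Thus, for $\xi$ in a dense open set, each point of $Z_W$ occurs exactly once in the spectrum.

For such $\xi$, every polynomial vanishing on $Z$ vanishes at the operators $\beta^\kappa(\xi)/D_\kappa$. By continuity this holds for all $\xi$.

**Step 2: descent to $\mathcal W$.** Let $\xi^0$ be as in the theorem, with polynomial $W_0$. Its stabiliser $\Gamma\subset\mathfrak S_m$ is generated by adjacent transpositions. For each of these put
$$\check R_i(\xi)=\frac{R_i(\xi)}{\zeta\xi_{i+1}-\zeta^{-1}\xi_i}.$$
This is holomorphic near $\xi^0$ and equals $1$ at $\xi^0$. It is the standard Hecke $R$-matrix, so it satisfies the Yang–Baxter equation and $\check R_i(\xi^{(i)})\check R_i(\xi)=1$.

We therefore obtain operators $\check R_w(\xi)$ for $w\in\Gamma$ with $\check R_{ww'}(\xi)=\check R_w(w'\xi)\check R_{w'}(\xi)$. Their average $G(\xi)$ satisfies
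$$G(\xi^0)=1,\qquad G(w\xi)\check R_w(\xi)=G(\xi).$$
By (3.4), the functions $G\beta^\kappa G^{-1}$ are $\Gamma$-invariant. Hence they are holomorphic functions of $W$ near $W_0$.

**Step 3: freeness.** Let $\mathcal O$ be the ring of holomorphic germs on $\mathcal W$ at $W_0$. By Steps 1 and 2, $\mathcal F=\mathcal H\otimes\mathcal O$ is a module over
$$\mathbb C[Z]\otimes_{\mathbb C[\mathcal W]}\mathcal O=\prod_{z\in Z_{W_0}}\mathcal O^{\mathrm{an}}_{Z,z}.$$
By Lemma 2.2 each factor is a regular local ring of dimension $m$, finite over $\mathcal O$. The corresponding summand $\mathcal F_z$ is free over $\mathcal O$, so it is zero or has depth $m$. By the Auslander–Buchsbaum formula it is free over $\mathcal O^{\mathrm{an}}_{Z,z}$.

The map $\mathrm w$ is open at $z$, so general nearby fibres have points near $z$. By Step 1 each of them occurs exactly once in the spectrum. Hence $\mathcal F_z$ has rank one. Specialising to $W_0$ shows that $\mathcal H$ is free of rank one over $\mathbb C[Z_{W_0}]$. In particular the action is faithful. ∎

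### 4.2. Reality and positivity

*Proof of Theorem 1.3(3).* At most two zeros of $x^N-c$ lie in $\Sigma$, so $W$ is admissible. If $N=3$, then $\dim\mathcal H=1$ and $Z_W$ is a single reduced point, necessarily real.

Let $N\ge4$. The $\xi_i$ lie in $\Sigma$, so no ratio $\xi_i/\xi_j$ equals $\omega$. All the $R_i$ are then invertible, and by (3.4) we may reorder the $\xi_i$ freely. Put the non-real ones in adjacent pairs $(\xi_i,\xi_{i+1})=(ae^{i\theta},ae^{-i\theta})$, with $a$ real and $|\theta|<\pi/N$.

On the two orthogonal eigenspaces of $T_i$, the operator $\check R_i$ acts by
$$1\qquad\text{and}\qquad\frac{\sin(\pi/N+\theta)}{\sin(\pi/N-\theta)}>0 .$$
These operators commute for different pairs, so their product $R$ is positive definite. Each $T_{w_S}^{-1}P_\kappa T_{w_S}$ is an orthogonal projection. Hence
$$\beta^\kappa(\xi)^*=\beta^\kappa(\bar\xi)=R\,\beta^\kappa(\xi)R^{-1}.$$
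The $\beta^\kappa$ are thus self-adjoint for the inner product $\langle\,\cdot\,,R\,\cdot\,\rangle$. They generate a reduced algebra and have real eigenvalues. Part (2) gives the first assertion.

Now let all $\xi_i>0$. Then $\beta^\kappa$ is positive semidefinite, and its kernel
$$L=\bigcap_ST_{w_S}^{-1}\ker P_\kappa$$
does not depend on $\xi$. By (3.4), $L$ is stable under the $T_i$. It is stable under every $\beta^{\kappa'}(\xi)$ with $\xi$ positive, hence under their coefficients $P_{\kappa'}$. So $L$ is spanned by a set of walks closed under exchanges of consecutive steps.

Such exchanges connect any two walks, since $\mathcal I$ is a distributive lattice. As $P_\kappa\ne0$, it follows that $L=0$. So all eigenvalues of $\beta^\kappa$ are positive. ∎

*Proof of Theorem 1.1.* Let $\mu[0]$ and $\nu[d]$ be the extreme elements of the support of $\gamma$. By (2.2), $\mathrm{Wr}_\gamma$ is proportional to $x^{|\mu[0]|}W$, where $W(0)=1$ and $\deg W=m$. Apply Theorem 1.3(3). ∎

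**Example 4.1.** For $n=k=2$ we have $s_{(2,1)}*h_1*h_1=2q\,s_{(1)}$. The two walks go from $(1,3)$ to $(2,4)$, through $(2,3)$ or $(1,4)$. Formula (1.2) gives
$$\beta^{(2,3)}+\beta^{(1,4)}=\xi_1+\xi_2,\qquad \beta^{(2,3)}\beta^{(1,4)}=\tfrac12\xi_1\xi_2 .$$
The second identity is the Plücker relation $p_{23}p_{14}=p_{13}p_{24}$. The two curves have
$$p_{23}=\tfrac12\Big(\xi_1+\xi_2\pm\sqrt{\xi_1^2+\xi_2^2}\Big).$$
For $\xi_{1,2}=e^{\pm i\theta}$ they cease to be real once $\theta$ passes $\pi/4$. So the angle in Theorem 1.1 cannot be increased in general.

### 4.3. The RSOS Hamiltonian and the classical limit

For $m\ge2$ put $T_m=\Pi T_{m-1}\Pi^{-1}$. Up to an additive constant, $T_1+\dots+T_m$ is the Hamiltonian of the critical RSOS chain, closed up by the twisted translation $\Pi$.

**Corollary 4.2.** *The operators $T_1+\dots+T_m$ and $\Pi$ lie in the algebra generated by the $\beta^\kappa(1,\dots,1)$. They have a common orthogonal eigenbasis indexed by the curves in $Z_{(1+x)^m}$.*

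*Proof.* By Theorem 1.3 this algebra has simple spectrum, so it is its own commutant. It commutes with $\Pi$ by (3.5). Differentiating (3.4) at $\xi=(1,\dots,1)$ gives
$$[T_i,\beta^\kappa]=(\zeta-\zeta^{-1})(\partial_{\xi_i}-\partial_{\xi_{i+1}})\beta^\kappa .$$
By (3.5) this holds for all $i$ modulo $m$. The sum over $i$ vanishes. ∎

**Remark 4.3.** Take $d=0$, fix $\mu$ and $\nu$, and let $N\to\infty$. Up to normalisation, $Z$ does not depend on $N$. Since $D_\kappa\to\prod_{a<b}(\kappa_b-\kappa_a)$, the map $\mathrm w$ tends to the ordinary Wronski map, which is finite by the same argument. A point of its fibre over a polynomial $W$ of degree $m$ is an isolated solution of $m$ equations on an $m$-dimensional manifold. It is therefore a limit of points of the fibres $Z_W$.

Hence a space of polynomials is real if its ordinary Wronskian has only real zeros, and it is totally nonnegative if these zeros are nonpositive. This recovers the reality theorem of [MTV1] and the nonnegativity theorem of [KP].

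## 5. Bijections between curves and walks

### 5.1. Vicious and osculating rows

Divide $\{1,\dots,m\}$ into consecutive blocks of sizes $r_1,\dots,r_l$. For the block belonging to $\Omega_s(a)$, write $s=n+\varepsilon(r-1)$ with $\varepsilon=\pm1$. Give it the parameters
$$-a^{-1}\big(\zeta^{\varepsilon(r-1)},\zeta^{\varepsilon(r-3)},\dots,\zeta^{\varepsilon(1-r)}\big).\tag{5.1}$$
The resulting $W$ is the polynomial of Lemma 2.3.

Call a vector *adapted* to the block if $T_i$ acts on it by $\varepsilon\zeta^\varepsilon$ whenever $i,i+1$ lie in the block. For the parameters (5.1) this eigenspace of $T_i$ is $\ker R_i(\xi)$. By (3.4), adapted vectors are therefore preserved by all $B(\varphi;\xi)$. Let $\mathcal H'\subset\mathcal H$ be the space of vectors adapted to every block.

For a single block, (3.1) shows that the vectors
$$\psi_+=\sum_{\mathbf y}\prod_{i<j}\sqrt{\sigma(y_i,y_j)}\;|\mathbf y\rangle,\qquad \psi_-=\sum_{\mathbf y}\operatorname{sgn}(\mathbf y)\prod_{i<j}\sqrt{\sigma(y_j,y_i)}\;|\mathbf y\rangle\tag{5.2}$$
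span the adapted subspaces of a generic module for $\varepsilon=1$ and $\varepsilon=-1$. The sign is taken relative to a fixed ordering.

**Lemma 5.1.** *Each chain (2.1) contributes a nonzero vector of $\mathcal H'$, supported on the walks through that chain. In particular $\dim\mathcal H'\ge K$.*

*Proof.* The steps within a strip have distinct labels $y_i$. In a horizontal strip no walker enters a site vacated earlier, so $y_j\ne\omega^{-1}y_i$ for $i<j$. In a vertical strip no walker moves twice, so $y_j\ne\omega y_i$ for $i<j$.

Hence all coefficients of $\psi_+$, respectively $\psi_-$, summed over the walks across the strip, are nonzero. By (3.1) these vectors are adapted. Take their tensor product along the chain. ∎

**Lemma 5.2.** *If the $a_i$ are real, the restrictions of the $\beta^\kappa$ to $\mathcal H'$ are self-adjoint.*

*Proof.* Let $\psi,\psi'\in\mathcal H'$. Within a block, the unitary operators $T_i$ act on both vectors by the same scalar. By (3.3), the Hermitian form $\langle\psi,(P_\kappa)_S\psi'\rangle$ depends only on the number of elements of $S$ in each block. The sum of $\xi_J$ over the $j$-element subsets of the block (5.1) is
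$$(-a)^{-j}\frac{[r]!}{[j]!\,[r-j]!},\tag{5.3}$$
which is real. So $\langle\psi,\beta^\kappa\psi'\rangle$ is a real linear combination of Hermitian forms. ∎

### 5.2. The Schubert conditions

**Lemma 5.3.** *A vector of $\mathcal H$ adapted to the block (5.1) is annihilated by $\tau(f)$, where*
$$f(y)=a\,\zeta^{\varepsilon(1-r)}\Big(\frac{\chi(\omega y)}{\chi(y)}\Big)^\varepsilon,\qquad \chi(y)=\prod_{i=1}^{r-1}(v_i-y).$$

*Proof.* **A single block.** Let $m=r$ and work in $M(\eta)$. Then $\psi_\varepsilon$ is an eigenvector of each $B^J$. The $T_i$ are symmetric for the standard bilinear form, so
$$(\psi_\varepsilon,(P_J)_S\psi_\varepsilon)=(\psi_\varepsilon,P_J\psi_\varepsilon).$$
We also have $\sum_{\mathbf y}\prod_{i<j}\sigma(y_i,y_j)=[r]!$ by [Ma, III (1.4)]. Together with (5.3), this shows that the eigenvalue of $B^J$ on $\psi_+$ is
$$(-a)^{-|J|}\prod_{i\in J,\ j\notin J}\sigma(\eta_i,\eta_j)=(-a\zeta^{1-r})^{-|J|}\frac{\Delta(\eta^J)}{\Delta(\eta^\varnothing)}.$$
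On $\psi_-$ it is $(-a\zeta^{r-1})^{-|J|}\Delta(\eta^{J^c})/\Delta(\eta)$.

In both cases, summing over $J$ shows that the eigenvalue of $\tau(f)$ is proportional to the determinant of the $r$ functionals
$$F\longmapsto \chi(\eta_j)F(\omega\eta_j)-\chi(\omega\eta_j)F(\eta_j),\qquad 1\le j\le r,$$
on polynomials of degree less than $r$. They all vanish at $F=\chi$, so the determinant is zero.

The element $E=\sum_w(\varepsilon\zeta^\varepsilon)^{\ell(w)}T_w$ maps $M(\eta)$ into $\mathbb C\psi_\varepsilon$. Hence $\tau(f)E=0$ in $\widehat H_r$. At $\zeta=e^{\pi i/N}$, the element $E$ acts on adapted vectors by $\sum_w\omega^{\varepsilon\ell(w)}$, which is nonzero because $r<N$. So $\tau(f)$ annihilates the adapted vectors in any $\widehat H_r$-module.

**Several blocks.** By (3.5) and $\Pi T_i=T_{i+1}\Pi$, we may assume that the given block is the last one. Group the terms of $\tau(f)$ according to the part $S'$ of $S$ outside the block. Let $j=|S'|$, and let $S''$ be the union of $S'$ and the block. By (3.2), the terms in this group add up to
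$$\xi_{S'}\;T_{w_{S''}}^{-1}\,f(Y_1)\cdots f(Y_j)\,\tau'(f)\,T_{w_{S''}}.$$
Here $\tau'(f)$ is the single-block operator in the copy of $\widehat H_r$ on the places $j+1,\dots,j+r$. The operator $T_{w_{S''}}$ takes vectors adapted to the last block to vectors adapted to these places. So each group annihilates the given vector. ∎

**Proposition 5.4.** *The curve belonging to a joint eigenvector in $\mathcal H'$ satisfies (1.1).*

*Proof.* The conditions at $0$ and $\infty$ hold by Corollary 3.4 and Lemma 2.2. Fix a block and put $u=a\zeta^{1-s}$. The $s$-string centred at $a$ is $u,u\omega,\dots,u\omega^{s-1}$, and $u^N=(-1)^{s-1}a^N$. By Lemma 5.3, the sum (3.10) with $r-1$ variables $v_i$ vanishes.

A function $F(z)$ on the $N$-th roots of unity defines the functional $x^c\mapsto u^cF(\omega^c)$ on $\mathbb C[x]/(x^N-u^N)$. The function $z^j$ gives evaluation at $u\omega^j$. Write $z_b=\omega^{\kappa_b}$.

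If $\varepsilon=1$, then $\Delta(v)\Delta(z)\prod_iQ_\kappa(v_i)$ is the Vandermonde determinant of size $s$ in the variables $(z,v)$. Expand it along the rows of the $v_i$, whose maximal minors are linearly independent. The vanishing of (3.10) then says that every $n\times n$ minor of the evaluation map $\gamma(u^N)\to\mathbb C^s$ is zero.

If $\varepsilon=-1$, use the Cauchy–Vandermonde formula
$$\frac{\Delta(v)\Delta(z)}{\prod_iQ_\kappa(v_i)}=\pm\det\Big(1,z_b,\dots,z_b^{s-1},\frac1{v_1-z_b},\dots,\frac1{v_{r-1}-z_b}\Big)_{1\le b\le n}.$$
The functions $1/(v-z)$ span all functions on the $N$-th roots of unity. So the $s$ evaluations, together with any $n-s$ further functionals, are dependent on $\gamma(u^N)$. Hence the $s$ evaluations are themselves dependent.

In both cases $\Omega_s(a)$ holds. ∎

### 5.3. Counting the solutions

*Proof of Theorem 1.2.* If $\mu[0]\not\le\nu[d]$, then $K=0$ and there are no solutions by Lemma 2.1. Otherwise Theorem 1.3(2) applies, since $W$ is admissible and has distinct zeros.

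By Lemma 2.2, $Z_W$ is a finite local complete intersection. So each local factor of $\mathbb C[Z_W]$ is Gorenstein and has a one-dimensional socle. As $\mathcal H$ is free of rank one, every joint eigenspace in $\mathcal H$ is a line.

By Lemma 5.2, $\mathcal H'$ has a basis of joint eigenvectors with real eigenvalues. These therefore give $\dim\mathcal H'$ distinct real curves, and they solve (1.1) by Proposition 5.4. Lemma 5.1 gives $\dim\mathcal H'\ge K$, while Lemma 2.3 bounds the length of the scheme of solutions by $K$. So $\dim\mathcal H'=K$, these curves are all the solutions, and each is a reduced point.

It remains to construct the bijection. For fixed signs of the $a_i$, the region $0<|a_1|<\dots<|a_l|$ is convex. The space $\mathcal H'$ does not depend on the $a_i$, and the joint spectrum on it is simple throughout this region. So the solutions form $K$ continuous sheets.

Let all ratios $|a_i/a_{i+1}|$ tend to zero. For $\kappa$ of rank $r_1+\dots+r_i$, formula (1.2) gives
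$$\beta^\kappa/(\xi_1\cdots\xi_{\operatorname{rk}\kappa})\longrightarrow P_\kappa .$$
By Lemma 5.1 and the equality $\dim\mathcal H'=K$, these projections have simple joint spectrum on $\mathcal H'$, indexed by the chains (2.1). On each sheet, therefore, exactly one Plücker coefficient $p_{\kappa^i}$ dominates in rank $r_1+\dots+r_i$. The map which sends the sheet to $(\kappa^0,\dots,\kappa^l)$ is a bijection onto the walker configurations. ∎
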